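\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\sd}{\mathsf{d}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\avg}{avg}

\title{A necessary and sufficient condition for almost sure local well-posedness of a derivative nonlinear wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider $-\partial_{tt}u+\Delta u=|\nabla u|^2$ on $\R^{1+d}$ with Wiener randomized initial data. For $d=3$, Bringmann constructed local solutions at regularities $s\ge1.984$. We treat all data in $H^1\times L^2$ and all dimensions. A local solution with $\nabla_{t,x}u\in L^1_tL^\infty_x$ exists almost surely if and only if the randomized initial gradient and velocity are almost surely bounded. Otherwise, there is almost surely no such solution. The proof sums the Picard series by means of a reverse H\"older inequality for Gaussian polynomials, which we derive from a transport-entropy inequality for rotations.
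\end{abstract}

\section{Introduction}
This paper concerns real-valued solutions of
\begin{equation}\label{nlw}
\begin{cases}
-\partial_{tt}u+\Delta u=|\nabla u|^2,\qquad (t,x)\in\R^{1+d},\\
u|_{t=0}=f_0,\quad \partial_tu|_{t=0}=f_1.
\end{cases}
\end{equation}
For $d=3$ and data in $H^s\times H^{s-1}$, the deterministic threshold is $s=2$, by the work of Ponce--Sideris \cite{PS} and Lindblad \cite{Lin}. The problem is governed by the $L^1_tL^\infty_x$-norm of the gradient, which gives uniqueness and propagates Sobolev regularity. Accordingly, we call $u$ a \emph{strong solution} on $[0,T]$ if it satisfies the Duhamel formulation of \eqref{nlw} and
\[
(u,\partial_tu)\in C([0,T];H^1\times L^2),\qquad \nabla_{t,x}u\in L^1([0,T];L^\infty).
\]
When $d\ge2$, even the linear flow does not preserve the boundedness of $\nabla_{t,x}u$, see \cite{Lit}. We will show that for random data, boundedness at time zero nevertheless decides whether a strong solution exists.

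The random data theory of dispersive equations goes back to Bourgain \cite{Bou} and Burq--Tzvetkov \cite{BT}. We use the real-valued Wiener randomization \cite{BOP,LM}. Fix an even $\varphi\in C_c^\infty(\R^d;[0,1])$ with $\sum_{k\in\Z^d}\varphi(\xi-k)=1$, and let $P_k$ be the Fourier multiplier with symbol $\varphi(\xi-k)$. Let $g_0$ be a standard real Gaussian and let $g_k$, $k\ne0$, be standard complex Gaussians, all independent apart from the relation $g_{-k}=\overline{g_k}$. For a real, possibly vector-valued, function $f\in L^2(\R^d)$, set
\[
f^\omega=\sum_{k\in\Z^d}g_k(\omega)P_kf.
\]

Chanillo, Czubak, Mendelson, Nahmod, and Staffilani \cite{CCMNS}, using random signs, bounded each Picard iterate for randomized $H^1\times L^2$ data in dimensions $d=2,3,4$. They left the existence of solutions open. Solutions were first constructed by Bringmann.

\begin{thm}[Bringmann \cite{Bri}]\label{thm:B}
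Let $d=3$, $s\ge1.984$, and $(f_0,f_1)\in H^s\times H^{s-1}$. Almost surely, \eqref{nlw} with data $(f_0^\omega,f_1^\omega)$ has a local solution with $(u,\partial_tu)\in C_t(H^s\times H^{s-1})$ and $u\in L^2_tW^{1.1,\infty}_x$.
\end{thm}

The adapted linear evolutions of \cite{Bri} were a precursor of the random averaging operators and random tensors of Deng, Nahmod, and Yue \cite{DNY1,DNY2}, which cover the probabilistically subcritical range for Schr\"odinger equations. These methods rely on gaining a power of the frequency. No such gain is available in the following theorem.

\begin{thm}[Main theorem]\label{main}
Let $d\ge1$, let $(f_0,f_1)\in H^1(\R^d)\times L^2(\R^d)$, and put $f=(f_1,\nabla f_0)$. For \eqref{nlw} with data $(f_0^\omega,f_1^\omega)$, exactly one of the following holds.
\begin{enumerate}
\item[(i)] Almost surely, $f^\omega\in L^\infty$ and there is a unique strong solution on some interval $[0,T(\omega)]$ with $T(\omega)>0$.
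\item[(ii)] Almost surely, $f^\omega\notin L^\infty$ and there is no strong solution on any interval $[0,T]$ with $T>0$.
\end{enumerate}
In case \textup{(i)}, $M=\E\|f^\omega\|_{L^\infty}$ is finite. For $0<T\le\min(1,c/M)$, the following holds outside an event of probability at most $CT^2\|f\|_{L^2}^2$. The solution exists on $[0,T]$, and the Picard series for $\nabla_{t,x}u$ converges absolutely in $C_tL^2_x\cap L^2_tL^\infty_x$. If $(f_0,f_1)\in H^s\times H^{s-1}$ with $s\geq 1$, then $(u,\partial_tu)\in C([0,T];H^s\times H^{s-1})$. The constants $c,C$ depend only on $d$ and $\varphi$.
\end{thm}

The nonlinear problem is thus reduced to the boundedness of one Gaussian series, which is a classical subject \cite{Kah,MP}. In terms of regularity, we recover the Paley--Zygmund threshold for random Fourier series.

\begin{cor}\label{cor}
If $\log^\alpha(2+|\nabla|)f\in L^2$ for some $\alpha>1/2$, then \textup{(i)} holds. In particular, it holds for all data in $H^s\times H^{s-1}$ with $s>1$. For $\alpha=1/2$, there are data for which \textup{(ii)} holds.
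\end{cor}

\begin{rem}
Uniqueness only requires $\nabla u\in L^1_tL^\infty_x$, so our solution agrees with the one in Theorem \ref{thm:B} when both exist. The proof uses no structure of the nonlinearity, and it applies to systems $\Box u=Q(\partial u,\partial u)$ with constant coefficients. It does use that the $g_k$ are Gaussian. Alternative (ii) makes no claim about solutions outside the strong class. For other obstructions to probabilistic well-posedness, see \cite{OOPT,OT}.
\end{rem}

We now outline the argument. The $n$-th term $V_n$ of the Picard series is a polynomial of degree $n$ in the Gaussians. Moment estimates lose a factor $n^{n/2}$ and cannot sum the series. Pathwise, the energy estimate gives
\[
\|V_n(t)\|_{L^2}\le\sum_{j=1}^{n-1}\int_0^t\|V_j\|_{L^{2n/j}}\|V_{n-j}\|_{L^{2n/(n-j)}}\,dt'.
\]
This recursion would close if $\|V_j\|_{L^{p/j}}\le e^{j(\Theta(p)-\Theta(2j))}\|V_j\|_{L^2}$ for a \emph{bounded} function $\Theta$. We prove an inequality of this form after replacing $|V_j|$ by a weighted Hilbert norm of all its derivatives with respect to the Gaussians. The weights decrease as $p$ grows.

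After localization in space, translations act on the Gaussians by rotations. We compare a function on Gaussian space with its average over small rotations by a variant of Talagrand's transport inequality \cite{Tal}. This step follows the semigroup method of Otto--Villani \cite{OV} and the dual formulation of Bobkov--G\"otze \cite{BG}. The averaging measures come from Fernique's lower bound for stationary processes, a Riesz product argument related to Chang's lemma \cite{Cha,Lee}, and an inequality of Regev and Stephens-Davidowitz \cite{RS}. For the converse, we stop at a finite $p$. A long partial sum of the Picard series then approximates any strong solution so well that the solution inherits the large values of the free wave.

\section{Notation and Preliminaries}
Constants $c,C$ depend only on $d$ and $\varphi$. The torus $\T^d=(\R/2\pi\Z)^d$ carries its Haar probability measure, and $|\theta|_\T=\operatorname{dist}(\theta,2\pi\Z)$. The letter $\Lambda$ denotes a finite symmetric subset of $\Z^d$, and $f_\Lambda^\omega=\sum_{k\in\Lambda}g_kP_kf$.

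\subsection{The First-Order System}
For $V=(V^0,V')=(\partial_tu,\nabla u)$, equation \eqref{nlw} with randomized data becomes
\begin{equation}\label{sys}
V(t)=S(t)f^\omega+\int_0^tS(t-t')B(V,V)\,dt'.
\end{equation}
Here $B(V,W)=(-V'\cdot W',0)$, and $S(t)$ is the group generated by $V\mapsto(\dv V',\nabla V^0)$. Its symbol is a unitary matrix, and its speed of propagation is one. The formula $u=f_0^\omega+\int_0^tV^0\,dt'$ identifies strong solutions with solutions $V\in C_tL^2_x\cap L^1_tL^\infty_x$ of \eqref{sys}. These are unique, by $B(V,V)-B(W,W)=B(V+W,V-W)$ and Gronwall's inequality. From now on, $f\in L^2(\R^d;\R^{1+d})$ is arbitrary. The Picard terms are
\begin{equation}\label{picard}
V_1=S(t)f^\omega,\qquad V_n=\sum_{j=1}^{n-1}\int_0^tS(t-t')B(V_j,V_{n-j})\,dt'.
\end{equation}

\subsection{Function Spaces}
Let $Q$ be either $\T^d$ or a cube $Q_z=z+[0,1]^d$, $z\in\Z^d$. For $2\le p<\infty$, define
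\[
\|F\|_{(p),Q}=\sup\Big\{\int_Q|F|\rho\,:\,0\le\rho\le e^p,\ \int_Q\rho\le1\Big\}.
\]
As $p\to\infty$, this norm increases to $\|F\|_{(\infty),Q}:=\|F\|_{L^\infty(Q)}$. By H\"older's inequality,
\begin{equation}\label{pq}
\|F\|_{L^1(Q)}\le\|F\|_{(p),Q}\le e^{p/q}\|F\|_{L^q(Q)},\qquad 1\le q\le\infty.
\end{equation}
The subscript $\ul$ indicates the supremum of a norm over the cubes $Q_z$. By finite speed of propagation, $S(t)$ is bounded on $L^2_\ul$, uniformly for $|t|\le1$.

We measure the data $f$, and even sequences $a\colon\Lambda\to[0,\infty)$, by
\[
E_p(f)=\sup_z\E\|f^\omega\|_{(p),Q_z},\qquad
[a]_p=\E\|Z_a\|_{(p),\T^d},\quad\text{where } Z_a(x)=\sum_{k\in\Lambda}a_kg_ke^{ik\cdot x}.
\]
Then $E_p(f)$ is finite for $p<\infty$ and increases to $E_\infty(f)$. Also, $\|a\|_{\ell^2}\le C[a]_p$.

\subsection{Gaussian Estimates}
The general facts used in this subsection can be found in \cite{LT}. The contraction principle states that $\E\|\sum c_kg_kx_k\|\le C\,\E\|\sum g_kx_k\|$ for vectors $x_k$ in any complex Banach space and $|c_k|\le1$. Since $\sum_k|P_kf(x)|^2\le C\|f\|_{L^2}^2$ for all $x$, Gaussian concentration gives
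\begin{equation}\label{var}
\operatorname{Var}\|f^\omega\|_{(p),Q_z}\le C\|f\|_{L^2}^2,\qquad 2\le p<\infty.
\end{equation}

The canonical distance of $Z_a$ is $\sd(x-y)$, where $\sd(x)^2=2\sum_ka_k^2(1-\cos k\cdot x)$. For $p\ge1$, let $\delta(p)$ be the least $\delta\ge0$ with $|\{\sd\le\delta\}|\ge e^{-p}$. The set $D(p)=\{\sd\le\delta(p)\}$ is symmetric, and
\begin{equation}\label{avgD}
2\sum_ka_k^2\avg_{D(p)}(1-\cos k\cdot x)\le\delta(p)^2.
\end{equation}

\begin{lem}[Entropy bounds]\label{lem:ent}
We have $\sum_{j\ge0}2^{j/2}\delta(2^j)\le C[a]_\infty$. For $2\le p<\infty$, we have $\sqrt p\,\delta(p)\le C[a]_p$.
\end{lem}
\begin{proof}
Let $\mathcal N(\delta)$ be the number of $\sd$-balls of radius $\delta$ needed to cover $\T^d$. Fernique's theorem for stationary Gaussian processes \cite[Chapter 13]{LT} states that
\[
\int_0^\infty\sqrt{\log\mathcal N(\delta)}\,d\delta\le C\,\E\sup|Z_a|.
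\]
If $\delta<\delta(2^j)$, then $\log\mathcal N(\delta)\ge2^j$. This proves the first bound.

For the second, take $N=\lfloor e^{p/2}\rfloor\ge2$ independent uniform points $x_i\in\T^d$. Since $|\{\sd<\delta(p)\}|\le e^{-p}$, they are pairwise $\delta(p)$-separated with probability at least $1/2$. In that case Sudakov's inequality gives $\E_g\max_i|Z_a(x_i)|\ge c\,\delta(p)\sqrt{\log N}$. For fixed $g$, the law of the maximizing point has density at most $N$. Hence $\E_x\max_i|Z_a(x_i)|\le\|Z_a\|_{(p),\T^d}$, and Fubini's theorem finishes the proof.
\end{proof}

\section{The reverse H\"older inequality}
Let $\Gamma=\{g\in\C^\Lambda:g_{-k}=\overline{g_k}\}$, a real Euclidean space with $|g|^2=\sum|g_k|^2$. The law $\gamma$ of $(g_k)_{k\in\Lambda}$ is its standard Gaussian measure. It is invariant under the rotations
\[
(U_xg)_k=e^{ik\cdot x}g_k,\qquad x\in\T^d.
\]
We need measures on $\T^d$ which are spread out, but under which $U_x$ is close to the identity.

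\begin{prop}[Averaging measures]\label{prop:meas}
Let $p_*\in[2,\infty]$, and let $a\colon\Lambda\to(0,\infty)$ be even with $[a]_{p_*}\le1$. Then there are an even $b\colon\Lambda\to(0,\infty)$ and a nondecreasing $K\colon[2,\infty)\to[0,\infty)$ with
\begin{equation}\label{budget}
\sum_ka_k^2b_k+\int_2^\infty\frac{K(p)}{p^2}\,dp\le C
\end{equation}
and the following property. For every finite $p\in[2,p_*]$, there is a probability measure $m_p$ on $\T^d$ with density at most $e^{K(p)}$ such that
\begin{equation}\label{angle}
\Big(\int|k\cdot x|_\T^2\,dm_p(x)\Big)^{1/2}\le C_0\Big(\frac{b_k}{b_k+p}\Big)^2\qquad\text{for all }k\in\Lambda.
\end{equation}
Here $C_0$ is an absolute constant.
\end{prop}
The proof is independent of the rest of the argument and is given in Section \ref{sec:meas}.

\subsection{A Transport Inequality}
\begin{lem}\label{lem:transport}
Let $m$ be a probability measure on $\T^d$, and let $\tau\colon\Lambda\to(0,\infty)$ be even with $\int|k\cdot x|_\T^2\,dm\le\tau_k^2$. Write $|h|_*^2=\sum_k|h_k|^2/\tau_k$. Suppose that $F,\widetilde F\colon\Gamma\to\R$ are continuous, grow at most linearly, and satisfy $\widetilde F(g')\le F(g)+\frac19|g-g'|_*^2$ for all $g,g'$. Then
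\[
\E\exp\Big(\widetilde F(g)-\int F(U_xg)\,dm(x)\Big)\le1.
\]
\end{lem}
\begin{proof}
Let $\mathcal W$ be the quadratic Wasserstein distance for $|\cdot|_*$. Let $\nu=\rho\gamma$ be a probability measure with $\log\rho$ bounded, and let $H=\int\log\rho\,d\nu$. We first show that
\begin{equation}\label{W}
\int\mathcal W\big(\nu,(U_x)_\#\nu\big)^2\,dm(x)\le9H.
\end{equation}
We use the following fact \cite[Theorem 8.3.1]{AGS}. If a weakly continuous curve of probability measures solves $\partial_r\nu_r+\dv(v_r\nu_r)=0$, then its $\mathcal W$-speed is at most $(\int|v_r|_*^2\,d\nu_r)^{1/2}$.

Let $\nu_r=\rho_r\gamma$ be the Ornstein--Uhlenbeck flow $\partial_r\nu_r=\dv(\gamma\,\tau\nabla\rho_r)$ starting from $\nu$, where $\tau$ acts diagonally. For $r>0$, the function $\psi_r=\nabla\log\rho_r$ is smooth and bounded. The velocity field is $-\tau\psi_r$, so the squared speed is at most
\[
I(r):=\sum_k\tau_k\int|\psi_{r,k}|^2\,d\nu_r=-\frac d{dr}\int\log\rho_r\,d\nu_r.
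\]
Since $\int_0^1I\le H$, we can fix $r\in(0,1)$ with $I(r)\le H$, and $\mathcal W(\nu,\nu_r)\le\sqrt H$.

Write $U_x=e^{\mathcal A}$ with $(\mathcal Ag)_k=i\alpha_kg_k$, where $\alpha$ is odd and $|\alpha_k|=|k\cdot x|_\T$. The map $\mathcal A$ is antisymmetric on $\Gamma$. The densities $\rho^\theta=\rho_r\circ e^{-\theta\mathcal A}$, $0\le\theta\le1$, therefore satisfy
\[
\partial_\theta(\rho^\theta\gamma)=-(\mathcal Ag\cdot\nabla\rho^\theta)\gamma=-\dv(\gamma\,\mathcal A\nabla\rho^\theta).
\]
Thus the rotated measures are also transported by the velocity field $\mathcal A\nabla\log\rho^\theta$. It follows that
\[
\mathcal W\big(\nu_r,(U_x)_\#\nu_r\big)^2\le\sum_k\frac{|k\cdot x|_\T^2}{\tau_k}\int|\psi_{r,k}|^2\,d\nu_r.
\]
The $m$-average of the right side is at most $I(r)\le H$. Since $U_x$ preserves $|\cdot|_*$, the triangle inequality gives \eqref{W}.

Let $\Psi=\widetilde F-\int F\circ U_x\,dm$. Integrating the hypothesis against couplings and using \eqref{W}, we get $\int\Psi\,d\nu\le H$. Take $\nu$ proportional to $e^{\Psi_L}\gamma$, where $\Psi_L$ is the truncation of $\Psi$ to $[-L,L]$. This gives $\log\E e^{\Psi_L}\le\int(\Psi_L-\Psi)\,d\nu$. The claim follows by dominated convergence as $L\to\infty$.
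\end{proof}

\subsection{Tensor Norms}
Let $\cH$ be a Hilbert space. An \emph{$n$-tensor} is a deterministic linear map $X\colon(\C^\Lambda)^{\otimes n}\to\cH$. For $g\in\Gamma$ and $w\in(0,\infty)^\Lambda$, define
\begin{equation}\label{tensor}
|X|_{g,w}^2=\operatorname{tr}\big(X(gg^*+\diag w)^{\otimes n}X^*\big)=\sum_{\xi_1,\dots,\xi_n}\|X(\xi_1\otimes\dots\otimes\xi_n)\|_\cH^2.
\end{equation}
In the sum, each $\xi_i$ runs through the list consisting of $g$ and the vectors $\sqrt{w_k}\,e_k$, $k\in\Lambda$. In particular, $|X|_{g,w}\ge\|X(g^{\otimes n})\|_\cH$. If $X\ne0$, then $|X|_{g,w}$ is bounded below by a positive number independent of $g$. Since \eqref{tensor} is a polynomial in $w$ with nonnegative coefficients, $\log|X|_{g,w}$ is nondecreasing and convex in $(\log w_k)_k$.

A shift of $g$ can be paid for by lowering the weights. If $w'_k<w_k$ for all $k$, then
\begin{equation}\label{shift}
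|X|_{g+h,w'}\le(1+\lambda)^{n/2}|X|_{g,w},\qquad\text{where }\lambda=\sum_k\frac{|h_k|^2}{w_k-w_k'}.
\end{equation}
Indeed, for $h\neq 0$ we have $hh^*\le\lambda\diag(w-w')$ and $(g+h)(g+h)^*\le(1+\lambda)gg^*+(1+\lambda^{-1})hh^*$. Hence $(g+h)(g+h)^*+\diag w'\le(1+\lambda)(gg^*+\diag w)$, and tensor powers preserve the order of positive matrices.

We will estimate the random variables
\[
\|X\|_{q,w}=\Big(\int_{\T^d}|X|_{U_xg,w}^q\,dx\Big)^{1/q}.
\]

\begin{lem}[One scale]\label{lem:one}
Let $m,\tau$ be as in Lemma \ref{lem:transport}, and suppose that $m$ has density at most $e^K$. Let $X\ne0$ be an $n$-tensor, let $q,A\ge1$, and suppose that $w_k-w_k'\ge5Aqn\tau_k$ for all $k$. Then
\[
\E\big(\|X\|_{Aq,w'}/\|X\|_{q,w}\big)^{Aq}\le e^{AK}.
\]
\end{lem}
\begin{proof}
By \eqref{shift}, Lemma \ref{lem:transport} applies to $F=Aq\log|X|_{g,w}$ and $\widetilde F=Aq\log|X|_{g,w'}$. Jensen's inequality gives
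\[
\int F(U_xg)\,dm\le A\log\int|X|_{U_xg,w}^q\,dm\le AK+Aq\log\|X\|_{q,w}.
\]
Thus $\E(|X|_{g,w'}/\|X\|_{q,w})^{Aq}\le e^{AK}$. The denominator and $\gamma$ are invariant under $U_x$, so we may replace $g$ by $U_xg$ in the numerator and integrate in $x$.
\end{proof}

\begin{prop}[All scales]\label{prop:RH}
Let $a$ and $p_*$ be as in Proposition \ref{prop:meas}, and let $\sigma=\|a\|_{\ell^2}$. There are weights $w(p)$, $p\ge2$, with $\sum_ka_k^2w_k(2)\le C$, and a function $\Theta\colon[2,\infty)\to[0,C]$ with $\Theta(2)=0$, such that the following holds. For an $n$-tensor $X$, write
\[
N_p(X)=\|X\|_{p/n,w(p)}.
\]
For every sequence $(X_n)_{n\ge1}$ of $n$-tensors, there is a random variable $Y\ge1$ with $\E(Y^2-1)\le\sigma^2$ such that
\begin{equation}\label{RH}
N_p(X_n)\le Y^{1-2n/p}\,e^{n(\Theta(p)-\Theta(2n))}\,N_{2n}(X_n)
\end{equation}
for all $n$ and all finite $p$ with $2n\le p\le p_*$.
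\end{prop}
\begin{proof}
Take $b$, $K$, and $m_p$ from Proposition \ref{prop:meas}. Adding $\sigma^{-2}$ to each $b_k$ preserves its conclusions, so we may assume $b_k\ge\sigma^{-2}$. Let $\tau_k(p)$ be the right side of \eqref{angle}, and set
\[
w_k(p)=60C_0b_k\exp\Big(\frac{b_k}{b_k+p}+\frac1p\Big),\qquad A(p)=4+\frac1{(\sigma p)^2},\qquad \Theta(p)=3\int_2^p\frac{K(r)+\log r}{r^2}\,dr.
\]
The bounds on $w(2)$ and $\Theta$ follow from \eqref{budget}. Moreover,
\[
w_k(p)-w_k(3p/2)\ge20C_0\Big(\frac{p\,b_k^2}{(b_k+p)^2}+\frac1{\sigma^2p}\Big)\ge5A(p)\,p\,\tau_k(p).
\]
We may ignore those $n$ for which $X_n=0$. For the others, define
\[
R_{n,p}=\frac{\|X_n\|_{A(p)p/n,\,w(3p/2)}}{N_p(X_n)},\qquad y_{n,p}=p^{-1}e^{-K(p)}R_{n,p}^{p/n}.
\]
Lemma \ref{lem:one} and the inequality $2^{-x}\le1/x$ give $\E\, y_{n,p}^{A(p)}\le p^{-A(p)}\le\sigma^2p^{-2}$. Put $p_{n,l}=2n(3/2)^l$ for $l\ge0$, and let
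\[
Y=\max\Big(1,\ \sup_{n,l\,:\,p_{n,l}\le p_*}y_{n,p_{n,l}}^{3/2}\Big).
\]
Since $A(p)\ge3$, we obtain $\E(Y^2-1)\le\sigma^2\sum_{n,l}p_{n,l}^{-2}\le\sigma^2$.

Now let $p=p_{n,l}\le p_*$ and $p'=(1+\theta/2)p$ with $0\le\theta\le1$. Since $\log w_k(p)$ is convex in $p$ and $A(p)\geq 2$,
\[
w(p')\le w(p)^{1-\theta}w(3p/2)^\theta,\qquad \frac1{p'}\ge\frac{1-\theta}p+\frac\theta{A(p)p}.
\]
The convexity property of \eqref{tensor} and H\"older's inequality give $N_{p'}(X_n)\le R_{n,p}^\theta N_p(X_n)$. Since $\theta/p\le3\int_p^{p'}r^{-2}\,dr$, we conclude that
\[
\log\frac{N_{p'}(X_n)}{N_p(X_n)}\le\frac{\theta n}p\Big(K(p)+\log p+\frac23\log Y\Big)
\le n\big(\Theta(p')-\Theta(p)\big)+2n\Big(\frac1p-\frac1{p'}\Big)\log Y.
\]
Summing over consecutive intervals, starting from $p_{n,0}=2n$, proves \eqref{RH}.
\end{proof}

\section{The Picard terms $V_n$}
The goal of this section is the following estimate. Its constants do not depend on $\Lambda$ or $p_*$.

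\begin{prop}[Control of the Picard terms]\label{prop:picard}
Let $p_*\in[2,\infty]$, and let $E\in(0,\infty)$ satisfy $E\ge E_{p_*}(f)$. Let $V_n$ be the Picard terms with data $f_\Lambda^\omega$. There are a random variable $\beta\ge0$ and a measurable process $Y(t)\ge1$ with
\[
\E\beta^2\le C\|f\|_{L^2}^2,\qquad\E(Y(t)^2-1)\le CE^{-2}\|f\|_{L^2}^2,
\]
such that for all $0\le t\le1$ and $1\le n\le p_*/2$,
\begin{equation}\label{pointwise}
\|V_n(t)\|_{L^{p_*/n}_\ul}\le Y(t)\,\big(C(E+\beta)\big)^n\Big(\int_0^tY\Big)^{n-1}.
\end{equation}
In particular, there is a constant $C_*$ such that for $0<T\le1$, outside an event of probability at most $CE^{-2}\|f\|_{L^2}^2$,
\begin{equation}\label{integrated}
\|V_n\|_{L^2([0,T];L^{p_*/n}_\ul)}\le T^{-1/2}(C_*ET)^n\qquad\text{for all }1\le n\le p_*/2.
\end{equation}
\end{prop}

\subsection{Localization}
Write $P_kf=e^{ik\cdot x}v_k$. The functions $v_k$ have Fourier support in a fixed cube, and $v_{-k}=\overline{v_k}$. Fix a real $\chi\in C_c^\infty$ that equals one within distance $2$ of $Q_0$, and let $\chi_z=\chi(\cdot-z)$. We take $\cH=H^d(\R^d;\C^{1+d})$, which embeds into the bounded continuous functions and satisfies $\|B(v,v')\|_\cH\le C_B\|v\|_\cH\|v'\|_\cH$. The coefficients $a_k^z=\|\chi_zv_k\|_\cH$, $k\in\Lambda$, are even in $k$, and
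\begin{equation}\label{sumz}
\sum_z\sum_k(a_k^z)^2\le C\|f\|_{L^2}^2.
\end{equation}

\begin{lem}\label{lem:loc}
For all $p\in[2,\infty]$, $y\in\R^d$, and $z\in\Z^d$,
\[
\E\Big\|\sum_{k\in\Lambda}g_kv_k(y)e^{ik\cdot x}\Big\|_{(p),\T^d}\le CE_p(f)\qquad\text{and}\qquad[a^z]_p\le CE_p(f).
\]
\end{lem}
\begin{proof}
Fix a Schwartz function $\psi$ with compact Fourier support such that $v_k=\psi*v_k$ for all $k$. If $L$ is a sufficiently large fixed integer and $h=2\pi/L$, Poisson summation gives
\[
v_k(y)=h^d\sum_{l\in\Z^d}\psi(y-x-hl)\,v_k(x+hl)\qquad\text{for all }x,y.
\]
For a residue class $\kappa$ modulo $L\Z^d$, let $F_\kappa=\sum_{k\in\Lambda\cap\kappa}g_kP_kf$. The phase $e^{ihk\cdot l}$ is the same for all $k\in\kappa$, so
\[
\Big|\sum_{k\in\Lambda\cap\kappa}g_kv_k(y)e^{ik\cdot x}\Big|\le h^d\sum_l|\psi(y-x-hl)|\,|F_\kappa(x+hl)|.
\]
By contraction, $\E\|F_\kappa\|_{(p),Q_{z'}}\le CE_p(f)$ for every $z'$. Each translate of $[0,2\pi]^d$ meets boundedly many cubes. Summing in $l$ and $\kappa$ gives the first bound.

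The identity $v_k=\psi*v_k$ also gives $a_k^z\le C\sum_i\int\langle y-z\rangle^{-d-1}|v_k^i(y)|\,dy$, where $v_k^i$ are the components of $v_k$. The second bound therefore follows from the first, contraction, and Minkowski's inequality.
\end{proof}

\subsection{The Energy Recursion}
\begin{proof}[Proof of Proposition \ref{prop:picard}]
Fix $z$ and discard the $k$ with $a_k^z=0$. If none remain, then all $V_n$ vanish on $[0,1]\times Q_z$ and we set $Y_z=1$. Otherwise, Lemma \ref{lem:loc} allows us to apply Proposition \ref{prop:RH} to $a=a^z/(CE)$. Let $w$, $\Theta$, and $N_p$ be as in that proposition.

\medskip\noindent\textbf{Step 1: The tensors.}
The operators $S_k(t)=e^{-ik\cdot y}S(t)e^{ik\cdot y}$ are unitary on $\cH$. Define $X_1(t)e_k=S_k(t)(\chi_zv_k)$ and, abbreviating $e_{k_1}\otimes\dots\otimes e_{k_n}$ by $(k_1,\dots,k_n)$,
\[
X_n(t)(k_1,\dots,k_n)=\sum_{j=1}^{n-1}\int_0^tS_{k_1+\dots+k_n}(t-t')\,B\big(X_j(t')(k_1,\dots,k_j),\,X_{n-j}(t')(k_{j+1},\dots,k_n)\big)\,dt'.
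\]
The $n$-th Picard term with data $\chi_zf_\Lambda^\omega$ is the function $y\mapsto[X_n(t)(U_yg)^{\otimes n}](y)$. By finite speed of propagation, it equals $V_n$ on $[0,1]\times Q_z$. Hence
\begin{equation}\label{diag}
\|V_n(t)\|_{L^{p/n}(Q_z)}\le CN_p(X_n(t)),\qquad 2n\le p<\infty.
\end{equation}
Let $Y_z(t)$ be the random variable that Proposition \ref{prop:RH} assigns to $(X_n(t))_n$. By its explicit formula it is jointly measurable in $(t,\omega)$, and $\E(Y_z(t)^2-1)\le CE^{-2}\sum_k(a_k^z)^2$.

\medskip\noindent\textbf{Step 2: The recursion.}
Since $U_xe_k=e^{ik\cdot x}e_k$, we have
\[
|X_n(t)|_{U_xg,w}^2=\sum_{\xi_1,\dots,\xi_n}\|X_n(t)(U_x\xi_1\otimes\dots\otimes U_x\xi_n)\|_\cH^2,
\]
with the same list as in \eqref{tensor}. Each vector on the right is an $\cH$-valued trigonometric polynomial in $x$. These polynomials obey the recursion \eqref{picard}, with the first $j$ and last $n-j$ of the $\xi_i$ in the two factors. The propagator now applies $S_k(t)$ to the $k$-th Fourier coefficient, so it is unitary on $L^2(\T^d;\cH)$. The inequalities of Minkowski and H\"older, with the weight $w(2n)$, give
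\[
N_{2n}(X_n(t))\le C_B\sum_{j=1}^{n-1}\int_0^tN_{2n}(X_j(t'))\,N_{2n}(X_{n-j}(t'))\,dt'.
\]
Set $\mu_n(t)=e^{-n\Theta(2n)}N_{2n}(X_n(t))$. For $2n\le p_*$, we apply \eqref{RH} to both factors. The two powers of $Y_z$ add up to one, and we obtain
\[
\mu_n(t)\le C_B\sum_{j=1}^{n-1}\int_0^tY_z\,\mu_j\,\mu_{n-j}\,dt'.
\]
By Plancherel's theorem, $\mu_1^2=\sum_k(a_k^z)^2(|g_k|^2+w_k(2))$, which does not depend on $t$. Induction on $n$ yields
\begin{equation}\label{riccati}
\mu_n(t)\le\mu_1^n\Big(C_B\int_0^tY_z\Big)^{n-1}.
\end{equation}

\medskip\noindent\textbf{Step 3: All cubes.}
Let $Y=\sup_zY_z$ and $\beta^2=\sum_{z,k}(a_k^z)^2|g_k|^2$. Since $Y^2-1\le\sum_z(Y_z^2-1)$, the moment bounds follow from \eqref{sumz}. For each $z$ we have $\mu_1\le\beta+CE$. Now \eqref{diag}, \eqref{RH}, \eqref{riccati}, and $\Theta\le C$ give \eqref{pointwise}. If $p_*=\infty$, we let $p\to\infty$ in this last step.

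By Markov's inequality, $\beta\le E$ and $\int_0^TY^2\le2T$ outside an event of probability at most $CE^{-2}\|f\|_{L^2}^2$. This proves \eqref{integrated}.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
We may assume $f\ne0$. Suppose that $\|f^\omega\|_{L^\infty}\le R$ with probability $\kappa>0$. Then \eqref{var} gives $E_p(f)\le R+C\kappa^{-1/2}\|f\|_{L^2}$ for all $p$, so $E_\infty(f)<\infty$. Conversely, if $E_\infty(f)<\infty$, then \eqref{pointwise} with $n=1$ and $t=0$, together with Fatou's lemma, gives $\E\|f^\omega\|_{L^\infty}<\infty$. It remains to prove existence when $E_\infty(f)<\infty$ and non-existence when $E_\infty(f)=\infty$.

\medskip\noindent\textbf{Step 1: Existence.}
Let $E=(8C_*T)^{-1}$. If $T\le(8C_*M)^{-1}$, then $E\ge M\ge E_\infty(f)$. Let $V_n^N$ be the Picard terms for $\Lambda=\{|k|\le N\}$. By \eqref{integrated}, each of the events
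\begin{equation}\label{good}
\|V_n^N\|_{L^2_tL^\infty_x}\le T^{-1/2}8^{-n}\quad\text{for all }n
\end{equation}
has probability at least $1-CT^2\|f\|_{L^2}^2$. So does the event that \eqref{good} holds for infinitely many $N$. Fix such an $\omega$ for which the randomized series converges in $L^2$, and pass to the corresponding subsequence.

We have $\|B(V,W)\|_{L^1_tL^2_x}\le\|V\|_{L^1_tL^\infty_x}\|W\|_{L^\infty_tL^2_x}$. By induction on $n$, it follows that $V_n^N$ converges in $C_tL^2_x$ to the Picard term $V_n$ with data $f^\omega$, and that $V_n$ inherits the bound \eqref{good}. Placing the factor of lower degree in $L^1_tL^\infty_x$, we get
\[
\|V_n\|_{C_tL^2_x}\le2\sum_{1\le j\le n/2}8^{-j}\|V_{n-j}\|_{C_tL^2_x},\qquad\text{and hence}\qquad\|V_n\|_{C_tL^2_x}\le2^{1-n}\|f^\omega\|_{L^2}.
\]
Thus $V=\sum_nV_n$ converges absolutely in $C_tL^2_x\cap L^2_tL^\infty_x$ and solves \eqref{sys}. Letting $T\to0$ gives almost sure local existence.

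Suppose now that $f\in H^{s-1}$, so that the randomized series almost surely converges in $H^{s-1}$. The solutions $V^N=\sum_nV_n^N$ have smooth data and satisfy $\|V^N\|_{L^1_tL^\infty_x}\le1$. Recall the product estimate $\|B(V,V)\|_{H^r}\lesssim_r\|V\|_{L^\infty}\|V\|_{H^r}$ for $r\ge0$. Together with the classical local theory and uniqueness, it shows that the $V^N$ are smooth on $[0,T]$ and uniformly bounded in $L^\infty_tH^{s-1}_x$. Hence $V\in L^\infty_tH^{s-1}_x$, and \eqref{sys} gives $V\in C_tH^{s-1}_x$.

\medskip\noindent\textbf{Step 2: A lower bound for the free wave.}
From now on, $E_p(f)\to\infty$. Fix a small $\varepsilon>0$, to be chosen below. For a large integer $N$, set
\[
p=8N,\qquad E=E_p(f),\qquad T=\varepsilon/(C_*E).
\]
Then $T\to0$ as $N\to\infty$. Proposition \ref{prop:picard} holds equally for the group $S(-t)$. Apply \eqref{pointwise} for this group, with $n=1$, data $S(t)f$, and parameter $E_p(S(t)f)+\|f\|_{L^2}$. Using \eqref{pq} and letting $\Lambda$ increase to $\Z^d$, we obtain
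\[
E\le C\big(E_p(S(t)f)+\|f\|_{L^2}\big),\qquad0\le t\le1.
\]
For large $N$ and each $t\in[0,1]$, there is therefore a cube with $\E\|S(t)f^\omega\|_{(p),Q_z}\ge2cE$. By \eqref{var}, the inequality $\|S(t)f^\omega\|_{(p),\ul}\ge cE$ fails with probability at most $CE^{-2}\|f\|_{L^2}^2$. By Fubini's theorem and Markov's inequality, with probability $1-o(1)$ it holds on at least half of $[0,T]$. In that case
\begin{equation}\label{lower}
\int_0^T\|S(t)f^\omega\|_{(p),\ul}\,dt\ge c_0\varepsilon,
\end{equation}
where $c_0>0$ does not depend on $\varepsilon$. We choose $\varepsilon$ such that $2\varepsilon\le e^{-8}$ and $2e^2\varepsilon<c_0$.

Take $\Lambda$ so large that $\E\|f^\omega-f^\omega_\Lambda\|_{L^2}^2\le e^{-2p}$, and let $V_n$ be the Picard terms with data $f_\Lambda^\omega$. By Markov's inequality and \eqref{integrated}, with probability $1-o(1)$,
\begin{equation}\label{upper}
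\|f^\omega-f_\Lambda^\omega\|_{L^2}\le T^{-1}e^{-p},\qquad\|V_n\|_{L^2([0,T];L^{p/n}_\ul)}\le T^{-1/2}\varepsilon^n\quad(1\le n\le N).
\end{equation}
Hence almost every $\omega$ satisfies both \eqref{lower} and \eqref{upper} for infinitely many $N$.

\medskip\noindent\textbf{Step 3: Non-existence.}
Fix such an $\omega$ and consider only those $N$. Suppose that $V\in C_tL^2_x\cap L^1_tL^\infty_x$ solves \eqref{sys} on some interval. Then $\eta_N=\int_0^T\|V\|_{L^\infty}\,dt\to0$, and we may assume $\eta_N\le1$.

The sum $W=\sum_{n\le N}V_n$ solves \eqref{sys} with data $f_\Lambda^\omega$ and with nonlinearity $B(W,W)-\mathcal R$, where $\mathcal R$ is the sum of $B(V_j,V_{j'})$ over $j,j'\le N<j+j'$. Since $p/n\ge8$ for $n\le N$, \eqref{upper} gives
\[
\|W\|_{L^2_tL^8_\ul}\le2\varepsilon T^{-1/2},\qquad\|\mathcal R\|_{L^1_tL^2_\ul}\le T^{-1}\sum_{n>N}n\varepsilon^n\le T^{-1}(2\varepsilon)^N\le T^{-1}e^{-p}.
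\]
We have no useful $L^\infty$-bound for $W$, but it is large only on a very small set. Let
\[
h(t)=\sum_{n\le N}\varepsilon^{-n/2}\|V_n(t)\|_{L^{p/n}_\ul},\qquad\mathcal E_t=\{x:|W(t,x)|>h(t)+\|V(t)\|_{L^\infty}\}.
\]
Then $\int_0^Th\le1$, and Chebyshev's inequality for each $V_n$ gives $|\mathcal E_t\cap Q_z|\le N\varepsilon^{p/2}=N\varepsilon^{4N}$. Pointwise,
\[
|B(V,V)-B(W,W)|\le\big(2\|V(t)\|_{L^\infty}+h(t)\big)|V-W|+2|W|^2\mathbf 1_{\mathcal E_t}.
\]
By H\"older's inequality, the last term has $L^1_tL^2_\ul$-norm at most $8\varepsilon^2T^{-1}N^{1/4}\varepsilon^N\le T^{-1}e^{-p}$. Gronwall's inequality in $L^2_\ul$ now yields
\[
\|V-W\|_{L^\infty_tL^2_\ul}\le CT^{-1}e^{-p}.
\]
Finally, we write
\[
S(t)f^\omega=V-(V-W)-\sum_{n=2}^NV_n+S(t)(f^\omega-f_\Lambda^\omega).
\]
Using \eqref{lower}, \eqref{pq}, and \eqref{upper}, we find
\[
c_0\varepsilon\le\eta_N+Ce^{-p/2}+\sum_{n\ge2}(e\varepsilon)^n\le o(1)+2e^2\varepsilon^2.
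\]
As $N\to\infty$, this contradicts the choice of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\Lambda^j=\{2^{2^{j-1}}<|k|\le2^{2^j}\}$ for $j\geq1$. The inequalities of Bernstein and Khintchine give
\[
\E\|f_{\Lambda^j}^\omega\|_{L^\infty}\le C\,\E\|f_{\Lambda^j}^\omega\|_{L^{2^j}}\le C2^{j/2}\Big(\sum_{k\in\Lambda^j}\|P_kf\|_{L^2}^2\Big)^{1/2}=O\big(2^{j(1/2-\alpha)}\big).
\]
This is summable if $\alpha>1/2$.

For the example, let $\widehat\zeta=\varphi$, let $L$ be a large integer, and take
\[
f_0=0,\qquad f_1=\zeta(x)\sum_{|n|\ge3}a_ne^{iLnx_1},\qquad a_n=\big(\sqrt{|n|}\,\log|n|\,\log\log|n|\big)^{-1}.
\]
Since $\sum a_n^2\log|n|<\infty$, the hypothesis holds with $\alpha=1/2$. For $k=(Ln,0,\dots,0)$, the first component of $v_k(0)$ is $a_nP_0\zeta(0)$, and $P_0\zeta(0)>0$. Let $a$ be the sequence $(a_n)_{3\le|n|\le N}$, placed at these frequencies. If $E_\infty(f)$ were finite, Lemma \ref{lem:loc} and contraction would bound $[a]_\infty$ uniformly in $N$.

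By Parseval's identity, at most $4e^p$ frequencies satisfy $\avg_{D(p)}\cos k\cdot x\ge1/2$. Thus \eqref{avgD} gives $\delta(2^j)^2\ge c2^{-j}j^{-2}$ for $j\ge1$, once $N$ is large in terms of $j$. Since $\sum1/j=\infty$, this contradicts Lemma \ref{lem:ent}.
\end{proof}

\section{Construction of the averaging measures}\label{sec:meas}
It remains to prove Proposition \ref{prop:meas}. For $\kappa>0$, let $\vartheta_\kappa(\theta)=\sum_{n\in\Z}e^{-n^2/\kappa}e^{in\theta}$. This function is smooth, even, and, by Poisson summation, strictly positive. For a list $k_1,\dots,k_r\in\Z^d$, let $\nu_\kappa$ be the probability measure on $\T^d$ with density proportional to $\prod_i\vartheta_\kappa(k_i\cdot x)$. Its Fourier coefficients are even and nonnegative. The first inequality below is due to Regev and Stephens-Davidowitz \cite{RS}. We recall their proof, since it also yields the second.

\begin{lem}\label{lem:theta}
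For all $k,l\in\Z^d$,
\[
\widehat\nu_\kappa(k+l)+\widehat\nu_\kappa(k-l)\ge2\,\widehat\nu_\kappa(k)\widehat\nu_\kappa(l)\qquad\text{and}\qquad\widehat\nu_\kappa(k)^2\ge\widehat\nu_{\kappa/2}(k).
\]
\end{lem}
\begin{proof}
For $A\subset\Z^r$, let $\rho_\kappa(A)=\sum_{n\in A}e^{-|n|^2/\kappa}$. For a subgroup $L\subset\Z^r$ and $x\in\Z^r$, let $\phi_{L,\kappa}(x)=\rho_\kappa(L+x)/\rho_\kappa(L)$. The substitution $(n,n')\mapsto(n+n',n-n')$ gives
\begin{equation}\label{rot}
\rho_\kappa(L+x)\rho_\kappa(L+y)=\sum_{A\in L/2L}\rho_{2\kappa}(A+x+y)\,\rho_{2\kappa}(A+x-y).
\end{equation}
For $y=0$, this reads $\sum_A\rho_{2\kappa}(A+x)^2=\rho_\kappa(L+x)\rho_\kappa(L)$. Applying $2ab\le a^2+b^2$ in \eqref{rot}, we get
\begin{equation}\label{corr}
2\phi_{L,\kappa}(x)\phi_{L,\kappa}(y)\le\phi_{L,\kappa}(x+y)+\phi_{L,\kappa}(x-y).
\end{equation}
Now use \eqref{corr} for $(2L,2\kappa)$, at a point of $A\in L/2L$ and at $2x$. Since $A=-A$ and $\phi_{2L,2\kappa}(2x)=\phi_{L,\kappa/2}(x)$, it gives $\rho_{2\kappa}(A+2x)\ge\rho_{2\kappa}(A)\phi_{L,\kappa/2}(x)$. Inserting this into \eqref{rot} with $y=x$ yields $\phi_{L,\kappa}(x)^2\ge\phi_{L,\kappa/2}(x)$.

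Take $L=\{n:\sum n_ik_i=0\}$. Then $\widehat\nu_\kappa(\sum x_ik_i)=\phi_{L,\kappa}(x)$, and $\widehat\nu_\kappa$ vanishes off the group generated by the $k_i$. The lemma follows.
\end{proof}

The first inequality has the following consequence. If $F$ is smooth and even with $\widehat F\ge0$, then expanding $F$ in its Fourier series gives
\begin{equation}\label{mono}
\int\cos(k\cdot x)F\,d\nu_\kappa\ge\widehat\nu_\kappa(k)\int F\,d\nu_\kappa.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:meas}]
In the first three steps we assume $p_*=\infty$. Fix constants $c_1,C_1>0$ with
\[
e^{-C_1(1-\cos\theta)}\le\vartheta_1(\theta)/\vartheta_1(0)\le1-c_1(1-\cos\theta).
\]
For $j\ge0$, let
\[
\Lambda_j=\{k\in\Lambda:\avg_{D(2^j)}(1-\cos k\cdot x)\le c_1/(4C_1)\}.
\]
By \eqref{avgD}, $\sum_{k\notin\Lambda_j}a_k^2\le C\delta(2^j)^2$. Lemma \ref{lem:ent} shows that $j(k)=\min\{j:k\in\Lambda_j\}$ is finite for every $k\in\Lambda$, and that
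\[
\epsilon_j:=2^{j/2}\Big(\sum_{j(k)=j}a_k^2\Big)^{1/2}\qquad\text{satisfies}\qquad\sum_j\epsilon_j\le C.
\]

\medskip\noindent\textbf{Step 1: A short list for each $\Lambda_j$.}
Start with the empty list. As long as the associated measure $\nu_1$ satisfies $\widehat\nu_1(k)<1/2$ for some $k\in\Lambda_j$, append this $k$ to the list. After $r$ steps,
\[
e^{-2^j}e^{-c_1r/4}\le\int_{\T^d}\prod_{i=1}^r\frac{\vartheta_1(k_i\cdot x)}{\vartheta_1(0)}\,dx\le(1-c_1/2)^r.
\]
The upper bound comes from the selection rule, and the lower bound from Jensen's inequality on $D(2^j)$. The process therefore stops with a list $k_{j,1},\dots,k_{j,r_j}$, where $r_j\le C2^j$. For this list, $\widehat\nu_1\ge1/2$ on $\Lambda_j$. By Lemma \ref{lem:theta}, $\widehat\nu_\kappa\ge2^{-1/\kappa}$ on $\Lambda_j$ for every dyadic $\kappa\ge1$.

\medskip\noindent\textbf{Step 2: Combining the lists.}
For $J\ge0$, let $m^{(J)}$ be the probability measure with density proportional to
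\[
\prod_{j=0}^J\prod_{i=1}^{r_j}\vartheta_{64^{J-j}}(k_{j,i}\cdot x).
\]
Each $\vartheta_\kappa$ has nonnegative Fourier coefficients and constant term one, so the integral of this product is at least one. Also, $\vartheta_\kappa\le3\sqrt\kappa$ for $\kappa\ge1$. The density of $m^{(J)}$ is thus at most
\[
\exp\Big(C\sum_{j\le J}2^j(1+J-j)\Big)\le\exp(C_22^J).
\]
Let $k\in\Lambda_j$ with $j\le J$. Step 1 and \eqref{mono} give $\int\cos(k\cdot x)\,dm^{(J)}\ge2^{-64^{j-J}}$, and hence
\begin{equation}\label{decay}
\int|k\cdot x|_\T^2\,dm^{(J)}\le C\,64^{j-J}.
\end{equation}

\medskip\noindent\textbf{Step 3: Choice of scales.}
Define
\[
\lambda_J=2^{-J/2}+\sum_j2^{-|J-j|/2}\epsilon_j,\qquad p_J=2^J/\lambda_J.
\]
Then $\lambda_J\ge\epsilon_J$, $\sum_J\lambda_J\le C$, $p_0\le1$, and $2^{1/2}\le p_{J+1}/p_J\le2^{3/2}$. Set $b_k=p_{j(k)}$. For $p_J\le p<p_{J+1}$, set $m_p=m^{(J)}$ and $K(p)=C_22^J$. Then \eqref{budget} holds, because
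\[
\sum_ka_k^2b_k=\sum_j\frac{\epsilon_j^2}{\lambda_j}\le C,\qquad\int_2^\infty\frac{K(p)}{p^2}\,dp\le C_2\sum_J\lambda_J\le C.
\]
If $p\le b_k$, then \eqref{angle} is trivial. Otherwise $j=j(k)\le J$ and $(p/b_k)^4\le64^{J+1-j}$, so \eqref{angle} follows from \eqref{decay}.

\medskip\noindent\textbf{Step 4: Finite $p_*$.}
Let $D=D(p_*)$ and $\Lambda'=\{k\in\Lambda:\avg_D\cos k\cdot x\ge1/2\}$. The convolution of $Z_a$ with $\mathbf 1_D/|D|$ is bounded by $\|Z_a\|_{(p_*),\T^d}$. By contraction, $[a\mathbf 1_{\Lambda'}]_\infty\le C$. We apply the case already proved to a constant multiple of $a|_{\Lambda'}$, and set $b_k=p_*$ for $k\notin\Lambda'$. For these $k$, \eqref{angle} is trivial since $p\le p_*$. By \eqref{avgD} and Lemma \ref{lem:ent},
\[
\sum_{k\notin\Lambda'}a_k^2b_k\le p_*\delta(p_*)^2\le C.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AGS} L. Ambrosio, N. Gigli, and G. Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.
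\bibitem{BOP} \'A. B\'enyi, T. Oh, and O. Pocovnicu. On the probabilistic Cauchy theory of the cubic nonlinear Schr\"odinger equation on $\R^d$, $d\ge3$. \emph{Trans. Amer. Math. Soc. Ser. B}, 2:1--50, 2015.
\bibitem{BG} S. Bobkov and F. G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.}, 163:1--28, 1999.
\bibitem{Bou} J. Bourgain. Invariant measures for the 2D-defocusing nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.}, 176:421--445, 1996.
\bibitem{Bri} B. Bringmann. Almost sure local well-posedness for a derivative nonlinear wave equation. \emph{Int. Math. Res. Not.}, 2021. arXiv:1809.00220.
\bibitem{BT} N. Burq and N. Tzvetkov. Random data Cauchy theory for supercritical wave equations I: local theory. \emph{Invent. Math.}, 173:449--475, 2008.
\bibitem{Cha} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.}, 113:399--419, 2002.
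\bibitem{CCMNS} S. Chanillo, M. Czubak, D. Mendelson, A. Nahmod, and G. Staffilani. Almost sure boundedness of iterates for derivative nonlinear wave equations. arXiv:1710.09346.
\bibitem{DNY1} Y. Deng, A. Nahmod, and H. Yue. Invariant Gibbs measures and global strong solutions for nonlinear Schr\"odinger equations in dimension two. \emph{Ann. of Math.}, 200:399--486, 2024.
\bibitem{DNY2} Y. Deng, A. Nahmod, and H. Yue. Random tensors, propagation of randomness, and nonlinear dispersive equations. \emph{Invent. Math.}, 228:539--686, 2022.
\bibitem{Kah} J.-P. Kahane. \emph{Some random series of functions}. Cambridge University Press, second edition, 1985.
\bibitem{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach spaces}. Springer, 1991.
\bibitem{Lee} J. R. Lee. Covering the large spectrum and generalized Riesz products. arXiv:1508.07109.
\bibitem{Lin} H. Lindblad. A sharp counterexample to the local existence of low-regularity solutions to nonlinear wave equations. \emph{Duke Math. J.}, 72:503--539, 1993.
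\bibitem{Lit} W. Littman. The wave operator and $L_p$ norms. \emph{J. Math. Mech.}, 12:55--68, 1963.
\bibitem{LM} J. L\"uhrmann and D. Mendelson. Random data Cauchy theory for nonlinear wave equations of power-type on $\R^3$. \emph{Comm. Partial Differential Equations}, 39:2262--2283, 2014.
\bibitem{MP} M. Marcus and G. Pisier. \emph{Random Fourier series with applications to harmonic analysis}. Princeton University Press, 1981.
\bibitem{OOPT} T. Oh, M. Okamoto, O. Pocovnicu, and N. Tzvetkov. A remark on randomization of a general function of negative regularity. arXiv:2309.16504.
\bibitem{OT} T. Oh and N. Tzvetkov. On probabilistic ill-posedness. arXiv:2607.07628.
\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.}, 173:361--400, 2000.
\bibitem{PS} G. Ponce and T. Sideris. Local regularity of nonlinear wave equations in three space dimensions. \emph{Comm. Partial Differential Equations}, 18:169--177, 1993.
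\bibitem{RS} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.}, 31:749--757, 2017.
\bibitem{Tal} M. Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.}, 6:587--600, 1996.
\end{thebibliography}

\end{document}
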